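\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\CC{\mathbb{C}}
\def\QQ{\mathbb{Q}}
\def\PP{\mathbb{P}}
\def\FF{\mathbb{F}}
\def\Sh{\mathbb{S}}
\def\Gm{\mathbb{G}_m}
\def\a{\alpha}
\def\b{\beta}
\def\g{\gamma}
\def\s{\sigma}
\def\l{\lambda}
\def\e{\epsilon}
\def\G{\Gamma}
\def\Q{Q^{\vee}}
\def\ag{\mathcal{G}r}
\def\BB{\mathcal{B}}
\def\EE{\mathcal{E}}
\def\HH{\mathcal{H}}
\def\KK{\mathcal{K}}
\def\OO{\mathcal{O}}
\def\XX{\mathcal{X}}
\def\YY{\mathcal{Y}}
\def\MM{\overline{\mathcal{M}}}
\def\Bun{\mathfrak{B}}
\def\Sec{\mathfrak{S}}
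\def\Pre{\mathfrak{M}}
\def\fg{\mathfrak{g}}
\def\hh{\mathsf{h}}
\def\Hk{\mathsf{H}}
\def\Tr{\mathsf{T}}
\def\Fp{\mathsf{F}}
\def\xx{\mathbf{x}}
\def\hT{\widehat{T}}
\def\hL{\widehat{\Lambda}}
\def\hV{\widehat{V}}
\def\lla{\langle\!\langle}
\def\rra{\rangle\!\rangle}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\pt}{pt}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\GW}{GW}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\lie}{Lie}

\begin{document}
\title{Peterson--Lam--Shimozono's theorem in all genera}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Peterson's map carries the Pontryagin product of the affine Grassmannian to the small quantum product of a flag variety $G/P$. We show that the same map governs the Gromov--Witten classes of $G/P$ in every genus and with any number of markings. Each such class with Schubert insertions, in the equivariant Chow ring or $K$-theory of the moduli of stable curves, is the integral of the class of a Harder--Narasimhan stratum of $G$-bundles over a family of products of affine Schubert varieties.

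In genus zero we obtain a single deformation of the Pontryagin product which Peterson's map carries to the big quantum product of every $G/P$. We determine this deformation by a recursion whose only input is the fixed-point expansion of the affine Schubert classes.
\end{abstract}

\maketitle

\section{Introduction}\label{1}
Fix a simply-connected simple algebraic group $G$ over $\CC$ and a maximal torus $T$. Write $\hh$ for rational Chow theory or rational $K$-theory, and put $\e=0$ in the first case and $\e=1$ in the second. For the affine Grassmannian $\ag$ and the flag varieties $G/P$, Chow theory is singular (co)homology. The Pontryagin ring $V:=\hh^T(\ag)$ has a basis of affine Schubert classes $\xi_x$, $x\in W_{af}^-$, over $\Lambda:=\hh_T(\pt)$. Peterson's map is the $\Lambda$-linear map
\[
\Phi_P:V\to\hh_T(G/P)[q_i^{\pm1}],\qquad
\xi_{wt_\l}\mapsto \e^{\,d_P(wt_\l)}\,q^{\l+\Q_P}\s_{\widetilde w},
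\]
where $0^0=1$ and $d_P$ is the non-negative integer defined in Section \ref{2a}.

It is a ring homomorphism for the small quantum product. For $\e=0$, this was announced by Peterson \cite{Pet} and proved by Lam and Shimozono \cite{LS}, and Chow \cite{Chow} gave the geometric proof which is our starting point. For $\e=1$, it was conjectured for $G/B$ in \cite{LLMS} and proved by Kato \cite{Kato,KatoP}, and later by Chow and Leung \cite{CL}. These results concern curves of genus zero with three markings. We remove both restrictions.

Consider the stack of $G$-bundles on prestable curves of genus $g$ with a Borel reduction at one marking $p_0$. Over smooth curves it is divided into Harder--Narasimhan strata. The type $(P,\eta,v)$ of a stratum $S$ records the parabolic subgroup and the degree of the canonical reduction, and its position at $p_0$. The closure of $S$ defines a class $\Theta_S$. For $g=0$ the strata correspond to the opposite Schubert cells of $\ag$. Now take the trivial bundle on a stable curve $(C,p_0,\ldots,p_n)$, and modify it at each $p_i$, $i\geq1$, by a point of the affine Schubert variety $X_{x_i}$. Integrating $\Theta_S$ over $X_{x_1}\times\cdots\times X_{x_n}$ while the curve varies, we get a class
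\[\Aff_{g,n}(\Theta_S;\xi_{x_1},\ldots,\xi_{x_n})\in\hh_T(\MM_{g,n+1}).\]
Its definition (Section \ref{3c}) involves no moduli of maps. Let $\GW^{G/P}_{g,n+1}=\sum_d q^d\GW^{G/P}_{g,n+1,d}$ be the generating series of the Gromov--Witten classes of $G/P$.

\begin{theorem}\label{main}
Let $g\geq0$ and $n\geq1$ with $2g+n\geq2$, and let $S$ be a stratum of genus $g$ and type $(P,\eta,v)$. For all $a_1,\ldots,a_n\in V$,
\[
\Aff_{g,n}(\Theta_S;a_1,\ldots,a_n)=[q^\eta]\,\GW^{G/P}_{g,n+1}\big(\s^v,\Phi_P(a_1),\ldots,\Phi_P(a_n)\big).
\]
Moreover, every class $\GW^{G/P}_{g,n+1,d}(\s^v,\s_{v_1},\ldots,\s_{v_n})$ of every $G/P$ is equal to a single class $\Aff_{g,n}(\Theta_S;\xi_{x_1},\ldots,\xi_{x_n})$.
\end{theorem}

In genus zero the classes $\Aff_{0,n}$ define a product $\bullet$ on $V[[\tau]]$, where $\tau=\sum_x\tau_x\xi_x$ and the $\tau_x$ are formal variables. We call it the \emph{big Pontryagin product} (Definition \ref{5bdef}). It does not depend on $P$.

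\begin{theorem}\label{big}
The product $\bullet$ is commutative and associative, and at $\tau=0$ it is the Pontryagin product. For every $P$, Peterson's map carries it to the big quantum product of $G/P$:
\[\Phi_P(a\bullet b)=\Phi_P(a)\star_{\Phi_P(\tau)}\Phi_P(b).\]
\end{theorem}

Setting $\tau=0$ recovers the theorems quoted above, which are not used in our proof.

The product $\bullet$ can be computed from the affine Weyl group alone. Let $\hT:=T\times\Gm$, where $\Gm$ rotates the loop coordinate $z$, and let $\hbar$ be the Euler class of the tangent line at $z=0$. Let $\FF$ be the fraction field of $\hh_{\hT}(\pt)$. Sending $\xi_x$ to the fixed-point expansion of the $\hT$-equivariant class of $X_x$ defines a $\Lambda[\hbar^{\pm1}]$-linear map $\loc$ from $V[\hbar^{\pm1}]$ to the group algebra $\FF[\Q]$. Its matrix entries are the rational functions of Kostant and Kumar \cite{KK,Kum}.

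\begin{theorem}\label{explicit}
There is a unique series
\[J=1+\frac{\tau}{\hbar}+\sum_{k\geq2}\frac{J_k(\tau)}{\hbar^k}\in V[\hbar^{-1}][[\tau]],\qquad J_k(0)=0,\]
such that $\hbar\log(\loc J)\in\FF[\Q][[\tau]]$ has no pole along $\hbar=0$. It satisfies
\[\xi_x\bullet\xi_y=\frac{\partial^2J_2}{\partial\tau_x\partial\tau_y}.\]
\end{theorem}

\begin{remark}
The known theorems have been extended in other directions: to loop rotation and the affine nil-Hecke algebra \cite{GMP,ChowD,CCL}, and to $T^*(G/P)$ \cite{CCCL}. The Schubert formulae in these works concern the small quantum product. Big shift operators \cite{Iri,CCL} map the undeformed Pontryagin ring to the big quantum cohomology, but by a map which varies with the bulk parameter. Theorem \ref{big} keeps the map $\Phi_P$ and deforms the product.
\end{remark}

\begin{remark}
Chow \cite{Chow} proves that a moduli of sections over $\PP^1$ is regular, and counts its zero-dimensional components. In positive genus this regularity fails for a fixed bundle. We restore it by letting the bundle and the curve vary, and we replace the count by an affine space fibration between dense open parts of two such moduli. The smoothness of stable sections over a fixed smooth curve is due to Campbell \cite{Cam}; see also \cite{Yang}. Working with a universal cycle on a stack of bundles follows \cite{BHPSS}. Canonical reductions and Hecke modifications appear in quantum Schubert calculus in \cite{Woo} and \cite{Bel}, and our use of unirational fibers in $K$-theory follows \cite{BM}. Theorem \ref{explicit} follows the pattern by which a trivialized circle action produces genus-zero operations \cite{Bar,KMS}, and its proof adapts Iritani's method of shift operators \cite{Iri}.
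\end{remark}

\begin{remark}
For $g\geq1$, Theorem \ref{main} equates two geometric classes, and we do not give a recursion for them. Its dependence on $P$ cannot be removed as in Theorem \ref{big}. Indeed, for $\e=0$ the genus $g$ operation of $G/P$ with one output has degree $g\dim G/P$. Since $\Phi_B$ is graded and injective, an operation on $V$ compatible with all $\Phi_P$ would have degree $g\dim G/B>0$. But for $P=G$ the operation is non-zero of degree $0$.
\end{remark}

\section{Preliminaries}\label{2}
\subsection{Some notations}\label{2a}
Our conventions are those of \cite{Chow}. We have the roots $R\supset R^+$, the simple roots $\a_i$ $(i\in I)$, the Weyl group $W$, the coroot lattice $\Q$, and opposite Borel subgroups $B=B^+$ and $B^-$ with unipotent radicals $U^\pm$. A parabolic subgroup $P\supseteq B^+$ has the corresponding data $I_P,R_P^+,W_P,\Q_P$. Let $W^P$ be the set of minimal representatives of $W/W_P$, and let $\widetilde w\in W^P$ represent $wW_P$.

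For $x=wt_\l\in W_{af}:=W\ltimes\Q$ and $\a\in R^+$, put
\[
n_\a(x):=\begin{cases}-\a(\l)&w\a\in R^+\\-\a(\l)-1&w\a\notin R^+\end{cases}
\qquad\text{and}\qquad d_P(x):=\sum_{\a\in R_P^+}n_\a(x).
\]
We use two facts from \cite[Sections 3 and 10]{LS}. First, $x$ lies in the set $W_{af}^-$ of minimal representatives of $W_{af}/W$ if and only if $n_\a(x)\geq0$ for all $\a\in R^+$. Second, every coset in $W_{af}/(W_P\ltimes\Q_P)$ contains an element $x$ with $n_\a(x)=0$ for all $\a\in R_P^+$. These elements form the set $(W^P)_{af}$. So for $\e=0$ our $\Phi_P$ is the map of \cite{LS,Chow}.

\subsection{Flag varieties}\label{2b}
Let $o\in G/P$ be the base point, and put $o_w:=\dot w\cdot o$ for a lift $\dot w$ of $w\in W$. For $v\in W^P$, let $\s_v$ and $\s^v$ be the classes in $\hh_T(G/P)$ of $\overline{B^-o_v}$ and $\overline{B^+o_v}$. In $K$-theory these are the classes of the structure sheaves. Schubert varieties have rational singularities, so in both theories these classes are the pushforwards of $1$ from Bott--Samelson resolutions.

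For $d\in H_2(G/P)=\Q/\Q_P$, the class $\GW^{G/P}_{g,n+1,d}(\g_0,\ldots,\g_n)$ is the pushforward to $\MM_{g,n+1}$ of the product of $\prod_i\ev_i^*\g_i$ with the virtual class \cite{BehGW}, or the virtual structure sheaf \cite{Lee}, of $\MM_{g,n+1}(G/P,d)$. We allow coefficients in $\Lambda[[q_i]][q_i^{-1}]$, $i\in I\setminus I_P$. For a formal parameter $t$ and $m\geq3$, put
\[
\lla\g_1,\ldots,\g_m\rra_t:=\sum_{k\geq0}\frac1{k!}\int_{\MM_{0,m+k}}\GW^{G/P}_{0,m+k}(\g_1,\ldots,\g_m,t,\ldots,t),
\]
where $\int$ denotes pushforward to a point. The pairing $(a,b)_t:=\lla a,b,1\rra_t$ is perfect, and the big quantum product is defined by $(a\star_tb,c)_t=\lla a,b,c\rra_t$.

We need the following standard properties \cite{BehGW,Giv,Lee}, which hold equally for $G/P$-bundles over $\PP^1$.
\begin{enumerate}
\item (WDVV) The expression $\lla a\star_tb,c,d\rra_t$ is symmetric in $a,b,c,d$.
\item The virtual class is compatible with forgetting a marking. In particular, an additional insertion of $1$ multiplies a genus-zero invariant by $\e$.
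\end{enumerate}
Let $\partial_\phi$ be the derivative in $t$ along $\phi$. Then
\begin{equation}\label{2bder}
\partial_\phi(a,b)_t=\e\,(\phi\star_ta,b)_t\qquad\text{and}\qquad\partial_\phi(\psi\star_t)=\partial_\psi(\phi\star_t).
\end{equation}
The first equality is (2). The second holds because $(\partial_\phi(\psi\star_ta),c)_t=\lla\phi,\psi,a,c\rra_t-\e(\phi\star_t\psi\star_ta,c)_t$.

\subsection{Affine Grassmannian}\label{2c}
For a group $H$, write $LH=H((z))$ and $L^+H=H[[z]]$. Then $\ag=LG/L^+G$. Let $\BB\subset L^+G$ be the preimage of $B^-$. The $T$-fixed points of $\ag$ are $t^\mu:=\mu(z)L^+G$, $\mu\in\Q$. For $x=wt_\l\in W_{af}^-$, put
\[\dot x:=\dot w\l(z),\qquad X_x:=\overline{\BB\cdot t^{w(\l)}}.\]
Choose a reduced word of $x$, and let
\[\G_x:=\mathcal P_{i_1}\times^\BB\cdots\times^\BB\mathcal P_{i_\ell}/\BB\longrightarrow X_x\]
be the Bott--Samelson resolution \cite{Kum}. It is equivariant for $\BB$ and for changes of the coordinate $z$, and it is an isomorphism over the open cell. The class $\xi_x$ of $X_x$ is the pushforward of $1$ from $\G_x$. We write $t^\mu$ also for the class of this point. By localization, the Pontryagin product is determined by $t^\mu t^\nu=t^{\mu+\nu}$; see \cite{Chow,CL}.

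The group $\hT$ acts by $(t,u)\cdot\g(z)=t\g(u^{-1}z)$. The ring $\hL:=\hh_{\hT}(\pt)$ is $\Lambda[\hbar]$ if $\e=0$ and $\Lambda[\hbar,(1-\hbar)^{-1}]$ if $\e=1$. We identify $\hV:=\hh^{\hT}(\ag)$ with $V\otimes_\Lambda\hL$ through the Schubert bases. Let $\FF_{reg}\subset\FF$ be the local ring of $\hL$ at the prime $(\hbar)$. The tangent weights at the fixed points of $\G_x$ are real affine roots, so their Euler classes are units of $\FF_{reg}$. As $\loc$ is triangular for the Bruhat order, it induces an isomorphism
\begin{equation}\label{2cloc}
V\otimes_\Lambda\FF_{reg}\xrightarrow{\ \sim\ }\FF_{reg}[\Q].
\end{equation}

\subsection{Classes on stacks}\label{2d}
Our stacks are algebraic and locally of finite type over $\CC$, with affine stabilizers. For a smooth stack $\XX$, let $\hh(\XX)$ be the limit, over its quasi-compact open substacks, of the rational Chow rings \cite{Kre,BS} or of the rational Grothendieck rings of perfect complexes. There are pullbacks, and pushforwards along proper morphisms of Deligne--Mumford type; for Chow theory see \cite[Appendix B]{BS}. They satisfy the projection formula and flat base change. Resolution of singularities commutes with smooth morphisms \cite{KolR}, so it applies to quasi-compact stacks.

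\begin{lemma}\label{2dlemma}
Let $f_j:\YY_j\to\XX$ $(j=1,2)$ be proper morphisms of Deligne--Mumford type between smooth stacks, with $\YY_j$ irreducible. Let $U_j\subseteq\YY_j$ be dense open substacks which are representable over $\XX$. Suppose there is a dominant $\XX$-morphism $U_1\to U_2$ whose general fiber is irreducible and unirational of dimension $d$. Then $f_{1*}1=\e^df_{2*}1$.
\end{lemma}
\begin{proof}
We may assume $\XX$ is quasi-compact. Let $\YY_3$ be a resolution of the closure of the graph in $\YY_1\times_\XX\YY_2$. The general fiber of $\YY_3\to\YY_1$ is a point, and that of $\YY_3\to\YY_2$ is unirational of dimension $d$. So it suffices to prove $p_*1=\e^{e}$ for each of these two morphisms $p$, where $e$ is the relative dimension. In Chow theory this is the definition of the pushforward.

In $K$-theory we show that $\OO\to Rp_*\OO$ is an isomorphism. This can be checked over a smooth connected affine chart $Y$ of the target. The source then becomes a smooth Deligne--Mumford stack. Its coarse space has quotient singularities, which are rational. So $Rp_*\OO$ is unchanged if we replace the source by a resolution of its coarse space, and by Chow's lemma we may choose one which is projective over $Y$. Now compactify and apply \cite[Theorem 7.1]{Kol}: a surjective morphism $p$ of smooth projective varieties satisfies $Rp_*\OO=\OO$ if its general fiber is connected and has $H^{>0}(\OO)=0$. Smooth projective unirational varieties have this property.
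\end{proof}

\begin{definition}\label{2ddef}
Let $S$ be an irreducible constructible subset of a smooth stack $\XX$. Define $\Theta_S\in\hh(\XX)$ to be the pushforward of $1$ from a resolution of the reduced closure $\overline S$.
\end{definition}

By Lemma \ref{2dlemma}, the choice of resolution does not matter. In Chow theory $\Theta_S=[\,\overline S\,]$.

\section{The affine classes}\label{3}
\subsection{$G$-bundles}\label{3a}
Let $\Bun_{g,n}$ be the stack of tuples $(C,p_0,\ldots,p_n,E,F_0,\ldots,F_n)$, where
\begin{itemize}
\item $(C,p_0,\ldots,p_n)$ is a prestable pointed curve of genus $g$;
\item $E$ is a $G$-bundle on $C$;
\item $F_0$ is a $B^+$-reduction of $E|_{p_0}$, and $F_i$ is a $B^-$-reduction of $E|_{p_i}$ for $i\geq1$.
\end{itemize}
It is smooth over the smooth stack $\Pre$ of prestable pointed curves. Put $\Bun_g:=\Bun_{g,0}$. A point of $E/P$ over $p_i$ has \emph{position} $v\in W^P$ if, in a frame belonging to $F_i$, it lies in $B^+o_v$ for $i=0$, or in $B^-o_v$ for $i\geq1$.

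The \emph{degree} of a $P$-bundle $E_P$ is the element $\eta\in\Q/\Q_P$ such that $\deg(E_P\times^P\CC_{-\chi})=\chi(\eta)$ for all characters $\chi$ of $P$. Let $\overline\eta\in\Q\otimes\QQ$ be the $W_P$-invariant lift of $\eta$. On a smooth curve, every $G$-bundle has a unique \emph{canonical reduction} \cite{BehHN,Sch}. This is a reduction to some $P\supseteq B^+$ whose Levi bundle is semistable and whose degree satisfies $\a_i(\overline\eta)<0$ for all $i\notin I_P$.

\begin{definition}
A point $(C,p_0,E,F_0)$ of $\Bun_g$ with $C$ smooth has \emph{type} $(P,\eta,v)$ if the canonical reduction of $E$ is a $P$-reduction of degree $\eta$ with position $v$ at $p_0$. A \emph{stratum} is the set of all points of a given type, provided this set is non-empty.
\end{definition}

We will see in Lemma \ref{4aHN} that strata are irreducible and constructible, so that $\Theta_S\in\hh(\Bun_g)$ is defined.

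A point $\g\in\ag$ gives a $G$-bundle $E_\g$ on $\PP^1$, trivialized off $0$. The bundle $E_{t^\mu}$ is induced from a $T$-bundle, so each of its fibers has distinguished $B^\pm$-reductions. We will use two morphisms
\[j:\MM_{g,n+1}\times BT\to\Bun_{g,n}\qquad\text{and}\qquad j_\mu:B\hT\to\Bun_{0,1}.\]
The first is given by the trivial bundle with its standard reductions. The second is given by $(\PP^1,\infty,0,E_{t^\mu})$ with its distinguished reductions. Here $(t,u)\in\hT$ acts by $(z,h)\mapsto(uz,th)$ in the trivialization off $0$.

\subsection{Moduli of sections}\label{3b}
A \emph{contraction} is a morphism $c:\widetilde C\to C$ of prestable pointed curves such that $Rc_*\OO_{\widetilde C}=\OO_C$. It collapses some trees of rational curves and is an isomorphism elsewhere. A \emph{stable section} of $E/P$ is a stable map $s:\widetilde C\to E/P$ whose projection to $C$ is a contraction $c$. It defines a $P$-reduction $E_P$ of $c^*E$, whose degree we call the degree of $s$.

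Fix $P$. Let $\Sec_n(\eta)\to\Bun_{g,n}$ be the stack of stable sections of degree $\eta$. The reductions $F_i$ give an evaluation morphism
\[\ev:\Sec_n(\eta)\to[B^+\backslash G/P]\times[B^-\backslash G/P]^n.\]

\begin{definition}
For $v,v_1,\ldots,v_n\in W^P$, let $\Sec(\eta;v,v_1,\ldots,v_n)$ be the pullback under $\ev$ of the product of Bott--Samelson resolutions of $\overline{B^+o_v},\overline{B^-o_{v_1}},\ldots,\overline{B^-o_{v_n}}$. Define
\[Z(\eta;v,v_1,\ldots,v_n)\in\hh(\Bun_{g,n})\]
to be the pushforward of $1$ from this stack. For $n=0$ we write $\Sec(\eta;v)$ and $Z(\eta;v)$.
\end{definition}

The pushforward exists by Proposition \ref{4amain}. We denote by $\Sec^\circ(\eta;v,v_1,\ldots,v_n)$ the open substack where $\widetilde C$ is smooth, so that $\widetilde C=C$, and the positions are exactly $v,v_1,\ldots,v_n$. It is representable over $\Bun_{g,n}$.

\subsection{Construction of the affine classes}\label{3c}
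Let $\xx=(x_1,\ldots,x_n)$ with $x_i\in W_{af}^-$. For $i\geq1$, consider a formal coordinate at $p_i$ together with a trivialization of $E$ on the formal disc in which $F_i=B^-$. Such choices form a torsor over $\Bun_{g,n}$ whose structure group acts on $\G_{x_i}$. Let
\[\pi:\HH_\xx\to\Bun_{g,n}\]
be the associated bundle with fiber $\prod_i\G_{x_i}$. It is smooth and proper. By Beauville--Laszlo gluing \cite{BL}, a point of $\HH_\xx$ determines a bundle $E'$ which is identified with $E$ off $p_1,\ldots,p_n$. Let $f:\HH_\xx\to\Bun_g$ send this point to $(C,p_0,E',F_0)$.

\begin{definition}
Define $\Hk_\xx:=\pi_*f^*:\hh(\Bun_g)\to\hh(\Bun_{g,n})$ and
\[\Aff_{g,n}(\Theta;\xi_{x_1},\ldots,\xi_{x_n}):=j^*\Hk_\xx(\Theta).\]
Extend $\Aff_{g,n}$ to be $\Lambda$-linear in each of the last $n$ arguments.
\end{definition}

\begin{lemma}\label{3clemma}
The morphism $f$ is smooth, and its fibers over points with $C$ smooth are irreducible.
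\end{lemma}
\begin{proof}
Forgetting $p_1,\ldots,p_n$, without stabilizing, has these properties. So fix these points and $E'$, and trivialize $E'$ on the formal discs. The remaining datum at $p_i$ is a point of $\G'_{x_i}$, where
\[\G'_x:=\BB\backslash(\G_x\times_\ag LG)=\BB\backslash\mathcal P_{i_1}\times^\BB\cdots\times^\BB\mathcal P_{i_\ell}\times^\BB L^+G.\]
This is an iterated $\PP^1$-bundle over $B^-\backslash G$. Hence $\HH_\xx$ is a bundle with smooth irreducible fiber $\prod_i\G'_{x_i}$ over the stack of tuples $(C,p_0,\ldots,p_n,E',F_0)$.
\end{proof}

\section{Proof of main result}\label{4}
\subsection{Regularity of the moduli}\label{4a}

\begin{proposition}\label{4amain}
The stacks $\Sec_n(\eta)$ and $\Sec(\eta;v,v_1,\ldots,v_n)$ are smooth and irreducible. They are proper and of Deligne--Mumford type over $\Bun_{g,n}$. The morphism $\ev$ is smooth.
\end{proposition}
\begin{proof}
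First omit the reductions $F_i$, and call the resulting stacks $\Sec^\flat\to\Bun^\flat$. Locally on $\Bun^\flat$, the family $E/P$ is projective, and $\eta$ determines the degree of a stable section with respect to a suitable polarization. Let $M$ be the relative stack of genus $g$ stable maps of that degree whose $i$-th marking lies over $p_i$. It is proper and of Deligne--Mumford type over the base \cite{AO}. The formation of $Rc_*\OO$ commutes with base change, so $\Sec^\flat$ is open in $M$.

We claim that deformations of a point of $\Sec^\flat$ are the same as deformations of the pointed curve $\widetilde C$ with its $P$-bundle $E_P$. Let $\widetilde C_A$ be a deformation of $\widetilde C$ over an Artinian local ring $A$. As $R^1c_*\OO=0$, the sheaf $c_*\OO_{\widetilde C_A}$ is flat over $A$. It defines the unique deformation of $C$ to which the contraction extends. Moreover, $R\G(C,\ad E)=R\G(\widetilde C,c^*\ad E)$, so pullback identifies the deformations of $E$ with those of $c^*E$. This proves the claim.

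Bundles on curves are unobstructed, and the nodes of $\widetilde C$ can be smoothed. Hence $\Sec^\flat$ is smooth, and the locus where $\widetilde C$ is smooth is dense. This locus is the stack of $P$-bundles of degree $\eta$ on smooth pointed curves. It is irreducible, because the components of the stack of $P$-bundles on a smooth curve are indexed by $\pi_1(P)=\Q/\Q_P$.

Next we show that $\Sec^\flat$ is closed in $M$. A point of its closure is the special fiber of a family over a discrete valuation ring whose generic fiber has $\widetilde C=C$ smooth. The total spaces of the two families of curves are normal surfaces with singularities of type $A$, and $c$ is a proper birational morphism between them. These singularities are rational, so $Rc_*\OO=\OO$. By base change, the same holds on the special fiber. Thus $\Sec^\flat$ is proper over $\Bun^\flat$.

Finally, $\ev$ is a base change of the morphism $\Sec^\flat\to(BP)^{n+1}$ given by the fibers of $E_P$ at the markings. This morphism is smooth because $\Sec^\flat$ is. The two stacks in the statement are bundles over $\Sec^\flat$ with smooth irreducible projective fibers, and the remaining assertions follow.
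\end{proof}

\begin{lemma}\label{4aHN}
A stratum $S$ of type $(P,\eta,v)$ is irreducible and constructible, and $\Theta_S=Z(\eta;v)$.
\end{lemma}
\begin{proof}
Let $U\subseteq\Sec^\circ(\eta;v)$ be the open substack where the Levi bundle is semistable. Its image is $S$. So $U$ is non-empty, hence dense and irreducible, and the image of $\Sec(\eta;v)$ is $\overline S$. By the uniqueness of the canonical reduction, the fibers of $U$ over $S$ are single points. The general one is reduced, as we are in characteristic zero. Apply Lemma \ref{2dlemma} with $d=0$ to $\Sec(\eta;v)$ and a resolution of $\overline S$.
\end{proof}

\begin{lemma}\label{4aGW}
\begin{enumerate}
\item We have $j^*Z(\eta;v,v_1,\ldots,v_n)=\GW^{G/P}_{g,n+1,\eta}(\s^v,\s_{v_1},\ldots,\s_{v_n})$.
\item The element $j_\mu^*Z(\eta;v,v_1)\in\hL$ is the two-pointed genus-zero invariant of the variety $E_{t^\mu}/P$ in the section class of degree $\eta$, with insertions $\s^v$ and $\s_{v_1}$ pushed forward from the fibers over $\infty$ and $0$.
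\end{enumerate}
\end{lemma}
\begin{proof}
Since $\ev$ is smooth, $Z(\eta;v,v_1,\ldots,v_n)$ is the pushforward from $\Sec_n(\eta)$ of the product of the pulled-back Schubert classes. Write $\XX\to\Bun_{g,n}$ for $j$ or $j_\mu$. By base change, we only have to identify the refined pullback of $1$ to $\Sec_n(\eta)\times_{\Bun_{g,n}}\XX$ with the usual virtual class.

Let $\widetilde\Pre$ be the stack of contractions $\widetilde C\to C$. It is smooth by the preceding deformation argument. Let $\widetilde\XX$ and $\widetilde\Bun$ be the base changes of $\XX$ and $\Bun_{g,n}$ along the morphism $\widetilde\Pre\to\Pre$ which remembers $C$. Both $\XX$ and $\Bun_{g,n}$ are smooth over $\Pre$. So $\widetilde\XX$ and $\widetilde\Bun$ are smooth, and $\widetilde\XX\to\widetilde\Bun$ induces the same refined pullback.

The morphism $\Sec_n(\eta)\to\widetilde\Bun$ is an open part of a relative space of sections, with tangent complex $R\G(\widetilde C,s^*\mathcal T^{vert})$. Virtual pullbacks commute with refined pullbacks \cite{Man,Qu}. Hence our class is the virtual class relative to $\widetilde\XX$ defined by this complex.

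In case (1), a contraction onto a stable curve is the stabilization, so $\widetilde\XX=\Pre\times BT$. The fiber product is $[\MM_{g,n+1}(G/P,\eta)/T]$, and we obtain the definition of \cite{BehGW,Lee}. In case (2), we obtain the obstruction theory relative to the stack of degree one maps to $\PP^1$ with markings over $\infty$ and $0$. These maps are unobstructed, so this gives the usual virtual class cut by the two fibers.
\end{proof}

\subsection{Standard modifications}\label{4b}
Let $x=wt_\l\in W_{af}^-$ and let $p$ be a point of a smooth curve. Consider two $G$-bundles $E$ and $E'$ identified off $p$, a $B^-$-reduction $F$ of $E|_p$, and a section $s'$ of $E'/P$.

\begin{definition}\label{4bdef}
These data are \emph{standard of type $x$} if there are trivializations of $E$ and $E'$ on the formal disc at $p$ in which $F=B^-$, the section $s'$ is the constant $o$, and the identification $E'\to E$ is multiplication by $\dot x$. For a family, we ask for this \'etale locally on the base.
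\end{definition}

Changing the coordinate multiplies $\l(z)$ by an element of $L^+T$, so the condition does not depend on the coordinate.

\begin{proposition}\label{4bmain}
\begin{enumerate}
\item Given $(E',s')$, the pairs $(E,F)$ which are standard of type $x$ form a dense open subset of $\G'_x$.
\item For standard data, $s'$ extends across $p$ to a section $s$ of $E/P$. It has position $\widetilde w$ at $p$, and $\deg s=\deg s'-\l$ in $\Q/\Q_P$.
\item Given $(E,F,s)$ with position $\widetilde w$ at $p$, the standard pairs $(E',s')$ which induce $s$ form an affine space of dimension $d_P(x)$.
\end{enumerate}
In families, (2) remains true, and (1) and (3) describe \'etale locally trivial bundles.
\end{proposition}
\begin{proof}
Conjugation by $\dot x$ sends $z^k\fg_\a$ to $z^{k+\a(\l)}\fg_{w\a}$. Hence, for $\a\in R^+$,
\begin{equation}\label{4broots}
\begin{aligned}
z^k\fg_{-\a}\subset\lie(\dot x^{-1}\BB\dot x)&\iff k\geq-n_\a(x),\\
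z^k\fg_{\a}\subset\lie(\dot x^{-1}\BB\dot x)&\iff k\geq n_\a(x)+1.
\end{aligned}
\end{equation}

(1) The trivializations of $E'$ in which $s'=o$ form an $L^+P$-torsor. So the standard pairs form the $L^+P$-orbit of the base point in the dense open subset
\[\BB\backslash\BB\dot xL^+G=(L^+G\cap\dot x^{-1}\BB\dot x)\backslash L^+G\ \subseteq\ \G'_x.\]
Since all $n_\a(x)\geq0$, \eqref{4broots} gives $L^+U^-\subset\dot x^{-1}\BB\dot x$. The orbit is therefore the image of $L^+U^-\cdot L^+P$. This is the open subset of $L^+G$ lying over $U^-P\subseteq G$.

(2) In the trivialization of Definition \ref{4bdef}, we have $s=\dot x\cdot o=o_w$, which is constant. The $P$-bundles defined by $s'$ and $s$ agree off $p$, and their frames at $p$ differ by $\l(z)$. So the local generators of the line bundles associated with $\CC_{-\chi}$ differ by $z^{-\chi(\l)}$. The degree for $s'$ thus exceeds that for $s$ by $\chi(\l)$.

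(3) As $G\to G/P$ is smooth, $\BB$ acts transitively on the arcs in $G/P$ which start in $B^-o_w$. So there are trivializations of $E$ in which $F=B^-$ and $s=o_w$. They form a torsor under
\[\KK:=\BB\cap\dot w(L^+P)\dot w^{-1}=\BB\cap\dot x(LP)\dot x^{-1}.\]
The standard bundles $E'$ form the orbit $\KK\cdot t^{w(\l)}\subset\ag$, and $s'$ is determined by $s$. The group $\KK$ is the semidirect product of $T$, which fixes $t^{w(\l)}$, and a pro-unipotent group. So the orbit is an affine space. After conjugation by $\dot x^{-1}$, its tangent space is the image of $\lie(\dot x^{-1}\BB\dot x\cap LP)$ in $\fg((z))/\fg[[z]]$. By \eqref{4broots}, this is the sum of the lines $z^k\fg_{-\a}$ with $\a\in R_P^+$ and $-n_\a(x)\leq k<0$. There are $d_P(x)$ of them.

In a family, the two torsors above are \'etale locally trivial, and a point of either orbit lifts \'etale locally to the group. Sections on the formal disc and on the complement of $p$ glue by \cite{BL}. So the arguments apply to families, and they identify the loci in (1) and (3) with the bundles associated with these torsors.
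\end{proof}

\subsection{Final step}\label{4c}
We prove an identity on the stack of all bundles and then restrict it to the trivial one.

\begin{theorem}\label{4cmain}
Let $g,n\geq0$, let $P,\eta,v$ be arbitrary, and let $x_i=w_it_{\l_i}\in W_{af}^-$. Then in $\hh(\Bun_{g,n})$,
\[
\Hk_\xx\big(Z(\eta;v)\big)=\e^{\,\sum_id_P(x_i)}\;Z\Big(\eta-\sum_i\l_i\,;\,v,\widetilde w_1,\ldots,\widetilde w_n\Big).
\]
\end{theorem}
\begin{proof}
Put
\[\YY_1:=\HH_\xx\times_{\Bun_g}\Sec(\eta;v)\qquad\text{and}\qquad\YY_2:=\Sec\Big(\eta-\sum_i\l_i;v,\widetilde w_1,\ldots,\widetilde w_n\Big).\]
Both are proper and of Deligne--Mumford type over $\Bun_{g,n}$. By Lemma \ref{3clemma}, $\YY_1$ is smooth over $\Sec(\eta;v)$, with irreducible fibers over the dense open substack $\Sec^\circ(\eta;v)$. So both stacks are smooth and irreducible, by Proposition \ref{4amain}. Since $f$ is flat, the left-hand side is the pushforward of $1$ from $\YY_1$.

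Let $U_1\subseteq\YY_1$ be the locus over $\Sec^\circ(\eta;v)$ where the data are standard of type $x_i$ at $p_i$ for all $i\geq1$. It is open and dense by Proposition \ref{4bmain}(1). Let $U_2\subseteq\YY_2$ be the open substack $\Sec^\circ$. By Proposition \ref{4bmain}(2), replacing $(E',s')$ with $s$ defines a morphism $U_1\to U_2$ over $\Bun_{g,n}$. By Proposition \ref{4bmain}(3), it is surjective and its fibers are affine spaces of dimension $\sum_id_P(x_i)$. Lemma \ref{2dlemma} gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply $j^*$ to Theorem \ref{4cmain}, and use Lemma \ref{4aGW}(1) and multilinearity. For arbitrary $P,\eta,v$ we obtain
\begin{equation}\label{4ckey}
\Aff_{g,n}\big(Z(\eta;v);a_1,\ldots,a_n\big)=[q^\eta]\,\GW^{G/P}_{g,n+1}\big(\s^v,\Phi_P(a_1),\ldots,\Phi_P(a_n)\big).
\end{equation}
Together with Lemma \ref{4aHN}, this proves the first assertion.

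Now let $d,v,v_1,\ldots,v_n$ be given. By Section \ref{2a}, there are $w_it_{\l_i}\in(W^P)_{af}$ with $\widetilde w_i=v_i$ and $d+\sum_i\l_i=0$ in $\Q/\Q_P$. Choose $\kappa\in\Q$ with $\a_i(\kappa)=0$ for $i\in I_P$ and $\a_i(\kappa)$ large for $i\notin I_P$. Then $x_i:=w_it_{\l_i-\kappa}$ lies in $W_{af}^-$ and $d_P(x_i)=0$. The type $(P,-n\kappa,v)$ occurs in every genus, because a Levi bundle induced from a line bundle by the central cocharacter $\kappa$ is semistable. For this stratum and $a_i=\xi_{x_i}$, the right-hand side of \eqref{4ckey} is $\GW^{G/P}_{g,n+1,d}(\s^v,\s_{v_1},\ldots,\s_{v_n})$.
\end{proof}

\begin{remark}
Theorem \ref{main} also computes classes of strata. Take $\e=0$, $g\geq1$ and $n=1$, and fix a smooth curve. By the splitting axiom, the integral of $[\,\overline S\,]$ over $X_x$ is the coefficient of $q^\eta\s_v$ in the small quantum product $\big(\sum_u\s_u\star\s^u\big)^{\star g}\star\Phi_P(\xi_x)$. For $G=SL_2$ and the locus of bundles with a line subbundle of degree $m>0$, the value on the Schubert variety of dimension $2m+g-1$ is $2^g$.
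\end{remark}

\section{The big Pontryagin product}\label{5}
\subsection{Strata in genus zero}\label{5a}
Map $\ag$ to $\Bun_0$ by $\g\mapsto(\PP^1,\infty,E_\g,B^+)$. Pulling back and integrating defines a pairing $\langle\Theta,a\rangle\in\hL$ for $\Theta\in\hh(\Bun_0)$ and $a\in\hV$. We use the same notation for its $T$-equivariant version.

The opposite Schubert cells of $\ag$ are the orbits of $\BB^{opp}:=\{b\in G(\CC[z^{-1}]):b(\infty)\in B^+\}$. By the Birkhoff--Grothendieck theorem, they correspond bijectively to the points of $\Bun_0$ with smooth curve. For $y=wt_\l\in W_{af}^-$, let $S_y$ be the image of $t^{w(\l)}$. Its canonical reduction is the constant section $o_w$, of degree $\l$, for the parabolic subgroup whose Levi roots are those vanishing on $\l$. So the points $S_y$ have distinct types, and they are the strata. A quasi-compact open substack of $\Bun_0$ contains only finitely many of them. Put $\Theta_y:=\Theta_{S_y}$.

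\begin{lemma}\label{5apair}
The $\hT$-equivariant pairing $\langle\Theta_y,\xi_x\rangle$ is a rational number. It is zero unless $y\leq x$, and it is $1$ for $y=x$.
\end{lemma}
\begin{proof}
The trivial bundle on $(\PP^1,\infty,0)$ with opposite reductions is rigid, and the automorphism group of this point of $\Bun_{0,1}$ is $\hT$. So $j_0$ is an open immersion, and $\G_x\to\Bun_0$ is smooth by Lemma \ref{3clemma}. Hence the pairing is $\int_Y1$, where $Y$ is the pullback to $\G_x$ of a resolution of $\overline{S_y}$ by blow-ups. This $Y$ is smooth and projective. In Chow theory, $\int_Y1$ counts its isolated points. In $K$-theory, it is an integer because the connected group $\hT$ acts trivially on $H^i(Y,\OO_Y)$, by Hodge theory.

By smoothness, the preimage of $S_y$ is dense in $Y$. The variety $X_x$ meets the opposite cell of $y$ only if $y\leq x$, and for $y=x$ it meets it in a single point of its open cell \cite[Section 7.1]{Kum}. This gives the other two assertions.
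\end{proof}

\begin{lemma}\label{5aZ}
Let $g=0$. For any $P,\eta,v$, there are $y\in W_{af}^-$ and $d\geq0$ such that $Z(\eta;v)=\e^d\,\Theta_y$.
\end{lemma}
\begin{proof}
The image of $\Sec(\eta;v)$ is closed and irreducible, and its points with smooth curve are dense in it. So it equals $\overline{S_y}$ for some $y$. Let $Y$ be the fiber of $\Sec^\circ(\eta;v)$ over the point $S_y=(\PP^1,\infty,E,F_0)$. By Lemma \ref{2dlemma}, it suffices to show that $Y$ is irreducible and unirational.

The group $H$ of automorphisms of $(E,F_0)$ is the stabilizer in $\BB^{opp}$ of a $T$-fixed point. It is the semidirect product of $T$ and a unipotent group, so it is connected and solvable. Let $\mathcal Z$ be the irreducible stack of $P$-bundles of degree $\eta$ on the fixed curve $\PP^1$, together with a reduction $F_0$ for which the position at $\infty$ is $v$. Then $[Y/H]$ is a dense open substack of $\mathcal Z$. As $H$ is connected, $Y$ is irreducible.

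By Grothendieck's theorem for the Levi factor, every $P$-bundle on $\PP^1$ reduces to $B^+$. So it has a transition function $\nu(z)\exp A(z)$ with $\nu\in\Q$ and $A\in\lie(U^+)[z^{\pm1}]$. The choices of $F_0$ form the rational variety $P\dot v^{-1}B^+/B^+$. Thus $\mathcal Z(\CC)$ is covered by the images of countably many rational varieties. Since $\CC$ is uncountable, one of them, say $U$, has dense image. Shrink $U$ so that it maps to $[Y/H]$. Torsors under $H$ are Zariski locally trivial, so after shrinking further this map lifts to $Y$. Then $H\times U\to Y$ is dominant, and $Y$ is unirational.
\end{proof}

\subsection{Construction of the product}\label{5b}
By $V[[\tau]]$ we mean the module of arbitrary sums of monomials in the $\tau_x$ with coefficients in $V$. For $\Theta\in\hh(\Bun_0)$ and $a,b\in V[[\tau]]$, put
\[\lla\Theta;a,b\rra:=\sum_{k\geq0}\frac1{k!}\int_{\MM_{0,k+3}}\Aff_{0,k+2}(\Theta;a,b,\tau,\ldots,\tau).\]
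We claim that for $a,b\in V$, with $ab$ their Pontryagin product,
\begin{equation}\label{5bzero}
\lla\Theta;a,b\rra|_{\tau=0}=\langle\Theta,ab\rangle.
\end{equation}
The left-hand side pairs $a\otimes b$ with the pullback of $\Theta$ to $\ag\times\ag$, the space of modifications of the trivial bundle at $0$ and $1$. By localization we may take $a=t^\mu$ and $b=t^\nu$. The $T$-bundle obtained by modifying by $\mu$ at $0$ and by $\nu$ at $1$ is isomorphic to the one obtained by modifying by $\mu+\nu$ at $0$. This proves \eqref{5bzero}.

\begin{definition}\label{5bdef}
The \emph{big Pontryagin product} $a\bullet b\in V[[\tau]]$ is defined by
\[\lla\Theta_y;a\bullet b,1\rra=\lla\Theta_y;a,b\rra\qquad\text{for all }y\in W_{af}^-.\]
\end{definition}

This system has a unique solution. Indeed, for fixed $a_i\in V$, the family defining $\Aff_{0,n}(\Theta_y;a_1,\ldots,a_n)$ lands in a quasi-compact open substack of $\Bun_0$. So this class vanishes for all but finitely many $y$. By \eqref{5bzero}, solving for one monomial in $\tau$ at a time amounts to finding $c\in V$ with prescribed values $\langle\Theta_y,c\rangle$, almost all of them zero. By Lemma \ref{5apair} there is exactly one such $c$.

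\begin{proof}[Proof of Theorem \ref{big}]
By \eqref{5bzero}, $a\bullet b=ab$ at $\tau=0$. By Lemma \ref{5aZ}, the equation of Definition \ref{5bdef} also holds with $Z(\eta;v)$ in place of $\Theta_y$. By \eqref{4ckey},
\begin{equation}\label{5bkey}
\sum_\eta q^\eta\lla Z(\eta;v);a,b\rra=\lla\s^v,\Phi_P(a),\Phi_P(b)\rra_{\Phi_P(\tau)}.
\end{equation}
Apply this to the pairs $(a\bullet b,1)$ and $(a,b)$. We get
\[\big(\s^v,\Phi_P(a\bullet b)\big)_{\Phi_P(\tau)}=\lla\s^v,\Phi_P(a),\Phi_P(b)\rra_{\Phi_P(\tau)}\]
for all $v$, which is the homomorphism property. The map $\Phi_B$ sends the Schubert basis injectively into the basis $\{q^\l\s_w\}$. So $\bullet$ inherits commutativity and associativity from $G/B$.
\end{proof}

\subsection{Shift operators}\label{5c}
From now on $P=B$. Write $\Phi:=\Phi_B$ and $\partial_x:=\partial/\partial\tau_x$. Write $\star$ and $(\,,)$ for the product and the pairing at $\Phi(\tau)$, extended $\hL$-linearly.

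Fix $\mu\in\Q$. Let $r\mapsto r^\mu$ be the automorphism of $\hL$ induced by the automorphism $(t,u)\mapsto(t\mu(u)^{-1},u)$ of $\hT$. It fixes $\hbar$ and is the identity modulo $\hbar$. Call an additive map $A$ \emph{semilinear} if $A(r\,a)=r^\mu A(a)$ for $r\in\hL$. Translation by $\mu(z)$ on $\ag$ induces a semilinear map
\[\Tr_\mu:\hV\to\hV,\qquad\Tr_\mu(r\,t^\nu)=r^\mu\,t^{\mu+\nu}.\]

Let $\EE:=E_{t^\mu}/B$, and let $\iota_0,\iota_\infty:\hh_{\hT}(G/B)\to\hh_{\hT}(\EE)$ be the pushforwards from the fibers over $0$ and $\infty$. The action on the fiber over $0$ is twisted by the same automorphism of $\hT$. So $\iota_0$ is semilinear, while $\iota_\infty$ is linear. For $\phi=\Phi(\xi_x)=q^\l\s_w$, let $\widehat\phi$ be $q^\l$ times the class in $\EE$ of the associated bundle of Schubert varieties. Let $\hbar'$ be the Euler class of $T_\infty\PP^1$. Localization on $\PP^1$ gives
\begin{equation}\label{5cloc}
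\widehat\phi=\frac{\iota_0\phi}{\hbar}+\frac{\iota_\infty\phi}{\hbar'}\qquad\text{and}\qquad\frac1\hbar+\frac1{\hbar'}=\e.
\end{equation}

Consider the genus-zero correlators of $\EE$ at the parameter $\sum_x\tau_x\widehat{\Phi(\xi_x)}$, with a curve weighted by $q^\eta$ if its $B$-bundle has degree $\eta$. Let $\Fp_0$ and $\Fp_1$ be the contributions of the curves of degree $0$ and $1$ over $\PP^1$. Define a semilinear operator $\Sh$ by
\[(\Sh\a,\b)=\Fp_1(\iota_0\a,\iota_\infty\b).\]
Since $\EE$ is projective and the pairing is perfect, the matrix coefficients of $\Sh$ are series in $q$ and $\tau$ over $\hL$. In particular, they have no pole in $\hbar$.

For $\e=0$, the next lemma is due to Iritani \cite{Iri}, and the one after it is contained in \cite{CCCL}. We give proofs which cover both theories.

\begin{lemma}\label{5cflat}
For $\phi=\Phi(\xi_x)$, we have $\hbar\,\partial_x\Sh=\Sh\circ(\phi\,\star)-(\phi\,\star)\circ\Sh$.
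\end{lemma}
\begin{proof}
Let $a\cdot_0b$ and $a\cdot_1b$ be the parts of degree $0$ and $1$ over $\PP^1$ of the quantum product of $\EE$. The first is the fiberwise product, so
\[\iota_0\a\cdot_0\iota_0\b=\hbar\,\iota_0(\a\star\b),\qquad\iota_\infty\a\cdot_0\iota_\infty\b=\hbar'\iota_\infty(\a\star\b),\qquad\iota_0\a\cdot_0\iota_\infty\b=0.\]
The second satisfies $\Fp_0(a\cdot_1b,e,1)=\Fp_1(a,b,e)-\e\Fp_1(a\cdot_0b,e)$, by the definition of the product. Also $\Fp_0(a\cdot_1b,c,d)=\Fp_0(a\cdot_1b,c\cdot_0d,1)$. So the degree one part of the WDVV equation says that
\[\Fp_1(a\cdot_0b,c,d)+\Fp_1(a,b,c\cdot_0d)-\e\Fp_1(a\cdot_0b,c\cdot_0d)\]
is symmetric in $a,b,c,d$. Take $(a,b,c,d)=(\iota_0\a,\iota_0\phi,\iota_\infty\b,\iota_\infty1)$. Exchanging $b$ and $c$ shows that the expression is zero.

An insertion of $\iota_\infty1$ does not change $\Fp_1$. Indeed, the universal curve maps to $\PP^1$ by a contraction, so the pullback of the class of $\infty$ pushes forward to $1$. By \eqref{5cloc}, $\hbar-\e\hbar\hbar'=-\hbar'$. The vanishing therefore reads
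\[\Fp_1(\iota_0\a,\iota_0\phi,\iota_\infty\b)=\big(\Sh(\phi\star\a),\b\big).\]
Exchanging the roles of $0$ and $\infty$ gives $\Fp_1(\iota_0\a,\iota_\infty\phi,\iota_\infty\b)=(\phi\star\Sh\a,\b)$. Now differentiate the definition of $\Sh$, using \eqref{2bder} and \eqref{5cloc}:
\[\partial_x\Sh+\e\,(\phi\,\star)\circ\Sh=\frac1\hbar\,\Sh\circ(\phi\,\star)+\frac1{\hbar'}\,(\phi\,\star)\circ\Sh.\]
The result follows from $1/\hbar'=\e-1/\hbar$.
\end{proof}

\begin{lemma}\label{5csmall}
We have $\Sh|_{\tau=0}\circ\Phi=\Phi\circ\Tr_\mu$ on $\hV$.
\end{lemma}
\begin{proof}
Set $\tau=0$. By \eqref{5bzero} and \eqref{5bkey},
\[\sum_\eta q^\eta\langle Z(\eta;v),a\rangle=(\s^v,\Phi(a))\]
holds $T$-equivariantly. For $a=\xi_x$, the $\hT$-equivariant pairings on the left are rational numbers, by Lemmas \ref{5apair} and \ref{5aZ}. So the equality holds $\hT$-equivariantly for all $a\in\hV$.

Modifying $E_{t^\mu}$ at $0$ by $\g\in X_x$ gives $E_{\mu(z)\g}$. Hence $j_\mu^*\Hk_x(\Theta)=\langle\Theta,\Tr_\mu\xi_x\rangle$. Apply $j_\mu^*$ to Theorem \ref{4cmain} and use Lemma \ref{4aGW}(2). We obtain
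\[(\s^v,\Phi(\Tr_\mu\xi_x))=\sum_\eta q^\eta\,j_\mu^*\Hk_x(Z(\eta;v))=\Fp_1(\iota_0\Phi(\xi_x),\iota_\infty\s^v)=(\s^v,\Sh\Phi(\xi_x)).\]
Both maps in the statement are semilinear, so they agree.
\end{proof}

\subsection{The recursion}\label{5d}
\begin{proof}[Proof of Theorem \ref{explicit}]
We suppress $\loc$ from the notation, and call an element \emph{regular} if its coefficients lie in $\FF_{reg}$. By \eqref{2cloc}, this can be tested in either the Schubert basis or the fixed-point basis.

\emph{Uniqueness.} Suppose two such series differ, and let $\delta$ be the part of their difference of lowest degree in $\tau$. Then $\hbar\delta$ is regular and has coefficients in $\hbar^{-1}V[\hbar^{-1}]$. So $\delta=0$, a contradiction.

\emph{Construction.} By Theorem \ref{big}, \eqref{2bder} and the injectivity of $\Phi$, the operators $(\xi_x\bullet)$ commute and satisfy $\partial_x(\xi_y\bullet)=\partial_y(\xi_x\bullet)$. So the system
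\[\hbar\,\partial_xN=N\circ(\xi_x\bullet),\qquad N|_{\tau=0}=\id\]
has a unique solution $N=\id+N_1/\hbar+\cdots$, an invertible operator on $V[\hbar^{-1}][[\tau]]$. Put $J:=N(1)$. Then $\hbar\,\partial_xJ=N(\xi_x)$. Comparing powers of $\hbar$, we find that $J$ has the required form and that $\partial_x\partial_yJ_2=(\partial_xN_1)(\xi_y)=\xi_x\bullet\xi_y$. It remains to show that $Y:=\hbar\log J$ is regular.

\emph{Regularity.} Let $N'$ solve the same system for $G/B$, with $(\Phi(\xi_x)\,\star)$ in place of $(\xi_x\bullet)$. By Theorem \ref{big}, $\Phi N=N'\Phi$. By Lemma \ref{5cflat}, $N'\Sh N'^{-1}$ does not depend on $\tau$, so it equals $\Sh|_{\tau=0}$. Put $a_\mu:=N^{-1}\Tr_\mu J$. Lemma \ref{5csmall} gives
\[\Phi(a_\mu)=N'^{-1}\,\Sh|_{\tau=0}\,N'(1)=\Sh(1).\]
Hence $a_\mu=\sum_ya_\mu^y\xi_y$ is regular, and its constant term is $t^\mu$. We have
\[t^\mu J^\mu=\Tr_\mu J=N(a_\mu)=\sum_ya_\mu^y\,\hbar\,\partial_yJ,\]
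where the superscript $\mu$ on $J$ acts on the coefficients in the fixed-point basis. Dividing by $J$ in $\FF[\Q][[\tau]]$, we get
\begin{equation}\label{5deq}
t^\mu\exp\Big(\frac{Y^\mu-Y}{\hbar}\Big)=\sum_ya_\mu^y\,\partial_yY.
\end{equation}

Let $Y_k$ be the part of $Y$ of degree $k$ in $\tau$. Then $Y_1=\tau$ is regular. Suppose $Y_1,\ldots,Y_k$ are regular. Since $r^\mu\equiv r$ modulo $\hbar$ for $r\in\FF_{reg}$, the left-hand side of \eqref{5deq} is regular in degree $k$. On the right-hand side, every term of degree $k$ is regular except possibly $\sum_ya_\mu^y(0)\,\partial_yY_{k+1}$. So this sum is regular too, for every $\mu$. By \eqref{2cloc}, each $\xi_x$ is a finite $\FF_{reg}$-combination of the elements $t^\mu=\sum_ya^y_\mu(0)\xi_y$. Hence every $\partial_xY_{k+1}$ is regular, and so is $Y_{k+1}$.
\end{proof}

\begin{remark}
The characterization of $J$ is a recursion. Let $J_{<k}$ be the part of $J$ of degree less than $k$ in $\tau$, where $k\geq2$. Write the degree $k$ part of $-\log(\loc J_{<k})$ in the Schubert basis and expand it at $\hbar=0$. The terms with $\hbar^{-2},\hbar^{-3},\ldots$ form the degree $k$ part of $J$.

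For example, write $\loc=\loc|_{\hbar=0}\circ(\id+\hbar D+\cdots)$. Then, with Pontryagin products,
\[J_2=\frac{\tau^2}{2}-\frac{D(\tau^3)-3\tau D(\tau^2)+3\tau^2D(\tau)}{6}+O(\tau^4).\]
Under $\Phi_P$, the first term gives the three-pointed invariants of $G/P$, as in \cite{LS,Kato,KatoP}. The second gives the first-order term of the big quantum product, and hence the four-pointed invariants.
\end{remark}

\end{document}
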